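\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\op}{\mathrm{o}}
\newcommand{\cl}{\mathrm{c}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Purification Threshold of All-to-All Clifford Circuits]
{The Purification Threshold of All-to-All Random Clifford Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study $N$ qudits of prime dimension $q$, initially maximally mixed.
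  Each qudit undergoes random Clifford gates with random partners at rate $1$
  and is measured at rate $\mu$.
  We prove that the entropy per qudit at time $T$ has a deterministic limit
  as $N\to\infty$, and that this limit stays bounded away from zero as
  $T\to\infty$ exactly when $\mu<\mu_c=(q-1)(2q-1)/(q^2+1)$.
  For qubits, $\mu_c=3/5$.
  The surviving entropy density has order $(\mu_c-\mu)^{5/2}$,
  and at $\mu=\mu_c$ the entropy density has order $T^{-5}$.
  This confirms, for Clifford gates, the prediction that the
  measurement-induced transition of an all-to-all circuit
  occurs at the critical point of a tree.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{measurement-induced phase transition} was discovered by
Skinner, Ruhman, and Nahum \cite{SRN} and by Li, Chen, and Fisher \cite{LCF}.
It occurs in quantum systems that evolve by random gates
and are measured from time to time.
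Gullans and Huse \cite{GH} recast it as a transition in purification.
If the system starts in the maximally mixed state,
then frequent measurements drive its entropy density to zero,
while under rare measurements the entropy density settles on a positive plateau.
For qubits, most of what is known about the critical point and its exponents
comes from simulation, very often with random Clifford gates.

Nahum, Roy, Skinner, and Ruhman \cite{NRSR} studied the mean-field version of
the problem, in which each gate acts on a uniformly random pair of qubits.
Such an \emph{all-to-all} circuit looks locally like a tree.
For Haar-random gates and postselected outcomes,
they located the transition of the tree
and argued that the circuit has the same critical point.
They also analyzed the minimal cut of the circuit,
a classical model for the entropy,
and found that its density vanishes with exponent $5/2$.
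Vijay \cite{Vij} analyzed an all-to-all circuit with a special set of gates.
Later work treated trees with true measurements \cite{FNS}
and trees of Clifford gates \cite{FC,SHG}.

The difficulty lies in passing from the tree to the circuit.
For Clifford gates, the entropy is determined by the ranks of two sparse
random matrices over a finite field.
In the mixed phase the recursion on the tree has several stationary solutions,
and in such a situation local convergence need not determine a rank
(see \cite{CEGHR} for the theory in the standard models).
We know of no earlier proof that the entropy density of this circuit
converges, or of the location of its transition.

In this paper we settle both questions for uniformly random Clifford gates,
in every prime dimension.
We show that the entropy density converges,
that its threshold is the critical point of the tree,
and that its exponent is $5/2$, as for the minimal cut.
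We also find the rate at which the entropy decays at the threshold.

Our main observation is that one of the two ranks comes with
opposite extreme boundary conditions at the initial and final times.
Since time is continuous, we can slide one solution of the recursion past
another, in the manner of Berestycki and Nirenberg \cite{BN},
and conclude that the solution is unique.
Boundaries play a similar part in spatially coupled codes \cite{KRU}.
For the other rank, the symplectic structure and a pinning argument
of the kind used in \cite{Mon,CEGHR} confine the recursion to a region
where it is concave.
We then compute the entropy by interpolation,
changing one edge of the circuit at a time as in \cite{BGT}.

\section{Preliminaries}

\subsection{Monitored Clifford Circuits}

Fix a prime $q$.
There are $N$ qudits of dimension $q$, in the maximally mixed state at time $0$.
Each unordered pair of qudits receives independent uniform
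two-qudit Clifford gates at the times of a Poisson process of rate $1/(N-1)$.
Each qudit is measured in the computational basis
at the times of a Poisson process of rate $\mu$.
All these processes are independent.
Gates and measurements are called \emph{events}.
We write $S_N=S_N(T,\mu)$ for the von Neumann entropy, in base $q$,
of the state at time $T$ given the circuit and the measurement outcomes.

We recall the stabilizer description of this process \cite{AG,Got}.
Let $V=\FF_q^2$, with the symplectic form $\omega(v,v')=\det(v,v')$,
and give $V^N$ the direct sum form.
A \emph{line} is a one-dimensional subspace of $V$.
There are $q+1$ lines, and each is its own orthogonal complement.
Up to phases, the stabilizer group of the state at time $t$
is an isotropic subspace $\cS_t\subset V^N$, with $\cS_0=0$.
A gate applies a uniform element of $\Sp_4(\FF_q)$ to two factors of $V^N$.
A measurement of qudit $i$ replaces $\cS$ by $(\cS\cap Z_i^\perp)+Z_i$,
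where $Z_i$ is a fixed line $Z$ placed in the $i$th factor.
Whatever the outcomes are,
\begin{equation}
  S_N=N-\dim\cS_T .
\end{equation}
In particular, $S_N$ is nonincreasing in $T$.
We use nothing else about quantum mechanics.

\subsection{Webs}

Draw the circuit in $\{1,\dots,N\}\times[0,T]$.
The events divide the $N$ worldlines into \emph{edges}.
Give each measurement two lines, one for the edge before it and one for the
edge after it; for the moment, both are $Z$.
A \emph{web} (compare the Pauli webs of \cite{BLNPR})
assigns a vector $w_e\in V$ to each edge $e$, so that
\begin{itemize}
  \item at a gate $g$, the pair of outgoing vectors is the image under $g$
  of the pair of incoming vectors;
  \item at a measurement, each of the two adjacent vectors lies in its line.
\end{itemize}
A web is \emph{open} if it vanishes at time $0$,
and \emph{closed} if it vanishes at both times $0$ and $T$.
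Let $K^\op$ and $K^\cl$ be the spaces of open and closed webs.
By induction on the events, $\cS_T$ is the set of values at time $T$
of open webs. Therefore
\begin{equation}\label{eq-ranks}
  S_N=N-\dim K^\op+\dim K^\cl .
\end{equation}

From now on, all the lines of the measurements are taken to be
independent and uniform. This does not change the law of $S_N$.
Indeed, an edge between two measurements has no effect on $\cS_T$.
On each other edge adjacent to a measurement,
change basis by an independent uniform element of $\SL_2(\FF_q)$.
This preserves $\dim\cS_T$ and makes the line uniform,
while the gates remain independent and uniform, and independent of the lines.

To \emph{cut} a worldline at a point is to split the edge there in two.
The resulting \emph{loose ends} carry no constraint.

\begin{lem}\label{lem-conservation}
  For any two webs $w,w'$ of a circuit with finitely many cuts,
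  \[
    \sum_e \pm\,\omega(w_e,w'_e)=0 .
  \]
  The sum is over the loose ends and the ends at times $0$ and $T$,
  with sign $+$ for the later end of an edge and $-$ for the earlier end.
\end{lem}
\begin{proof}
  The sum over both ends of every edge is zero.
  The four terms at a gate cancel, since the gate is symplectic.
  The terms at a measurement vanish, since lines are isotropic.
\end{proof}

\section{Results}

\subsection{The Entropy Density}

Our first result is the existence of the infinite volume limit.

\begin{thm}\label{thm-limit}
  For all $\mu,T>0$ there is a number $s_T(\mu)$ such that
  \[
    \frac1N S_N(T,\mu)\longrightarrow s_T(\mu)
  \]
  almost surely and in mean as $N\to\infty$.
  It is nonincreasing in both $T$ and $\mu$.
\end{thm}

Corollary~\ref{cor-formula} expresses $s_T(\mu)$ through the unique solutions
of two boundary value problems for ordinary differential equations.

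\subsection{The Transition}

Define the \emph{plateau} and the \emph{critical rate} by
\begin{equation}
  s(\mu)=\lim_{T\to\infty}s_T(\mu),
  \qquad
  \mu_c=\frac{(q-1)(2q-1)}{q^2+1}.
\end{equation}
We write $A\asymp B$ if $A/B$ lies between positive constants
that depend only on $q$. Our main theorem is the following.

\begin{thm}\label{thm-main}
  The plateau $s(\mu)$ is positive if and only if $\mu<\mu_c$.
  More precisely:
  \begin{enumerate}
    \item for $0<\mu<\mu_c$, we have $s(\mu)\asymp(\mu_c-\mu)^{5/2}$;
    \item for $T\ge1$, we have $s_T(\mu_c)\asymp T^{-5}$;
    \item for $\mu>\mu_c$, the density $s_T(\mu)$ decays exponentially in $T$.
  \end{enumerate}
\end{thm}

\begin{rem}
  In \cite{NRSR} the circuit is parametrized by the fraction $r$ of events
  that are measurements, so that $r=2\mu/(1+2\mu)$.
  For qubits our threshold is $r_c=6/11$.
  As $q\to\infty$ it tends to $4/5$, the threshold of the minimal cut.
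\end{rem}

\begin{rem}
  We take $N\to\infty$ before $T\to\infty$.
  We do not estimate how long the plateau lasts at finite $N$,
  and our proofs do not cover Haar-random gates.
\end{rem}

\section{Messages on Trees}

\subsection{The Recursion}

Put $\nu=1+\mu$.
For $t\in[0,T]$ we define random trees $\TT_+(t)$ and $\TT_-(t)$.
The root edge of $\TT_+(t)$ runs from time $t$ into the past
for an exponential time of rate $\nu$, stopping at time $0$ if it gets there.
Suppose it stops at a time $s>0$.
With probability $\mu/\nu$ it ends at a measurement, with a uniform line.
Otherwise it ends at a uniform gate, whose other three edges are the roots of
independent copies of $\TT_+(s)$, $\TT_+(s)$, and $\TT_-(s)$.
The tree $\TT_-(t)$ is defined in the same way with time reversed,
so its root edge runs toward time $T$.

To truncate a tree at depth $k$, we declare each edge separated from the root
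by exactly $k$ gates to be a \emph{leaf}, and forget where it ends.
Now cut the first worldline of the circuit at time $t$,
and explore from the two loose ends to depth $k$ without crossing measurements.
A bounded number of gates is found,
and with probability $1-O(1/N)$ each leads to a new worldline.
So the explored region converges in total variation to
independent copies of $\TT_+(t)$ and $\TT_-(t)$, truncated at depth $k$.

Assign a subspace of $V$ to each leaf of a truncated tree.
The open \emph{message} of the tree is the set of root values of those open
webs whose leaf values lie in the assigned subspaces.
The closed message is defined likewise.
Messages of this kind appear for nonbinary codes in \cite{RU}
and for Clifford trees in \cite{FC,SHG}.
They are computed from the leaves inward by the map
\begin{equation}
  \Gamma_g(A,B,C)=\{v\in V:(v,c)\in g(A\times B)\text{ for some }c\in C\},
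\end{equation}
where $g$ is the gate or its inverse. This map is increasing in $A,B,C$.
A vector $v'$ is orthogonal to $\Gamma_g(A,B,C)$ if and only if
$(v',0)\in g(A^\perp\times B^\perp)+(0\times C^\perp)$. Hence
\begin{equation}\label{eq-duality}
  \Gamma_g(A,B,C)^\perp=\Gamma_g(A^\perp,B^\perp,C^\perp).
\end{equation}
Thus three lines produce a line, and three isotropic subspaces
produce an isotropic subspace.

\begin{lem}\label{lem-gate}
  Let $g$ be uniform. Independently, let $A,B,C$ be lines with probabilities
  $u,u,v$, and zero otherwise.
  Then $\Gamma_g(A,B,C)$ is a line with probability
  \begin{equation}\label{eq-G}
    G(u,v)=\frac{2u+(q-1)(u^2+2uv)+(q-1)(q-2)u^2v}{q^2+1}.
  \end{equation}
\end{lem}
\begin{proof}
  The subspace $U=g(A\times B)$ is uniform among the isotropic subspaces of
  its dimension. If $U=0$, the output is zero.
  If $\dim U=1$, the output is a line with probability
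  $(q^2-1)|C|/(q^4-1)=|C|/(q^2+1)$.
  If $\dim U=2$ and $C$ is a line, the output is a line by \eqref{eq-duality}.
  If $\dim U=2$ and $C=0$, the output is a line exactly when $U$ is a product
  of two lines. This holds for $(q+1)^2$ of the $(q+1)(q^2+1)$
  isotropic planes. So
  \[
    (q^2+1)G=2u(1-u)\bigl(1+(q-1)v\bigr)+u^2\bigl(q+1+(q^2-q)v\bigr),
  \]
  which expands to \eqref{eq-G}.
\end{proof}

Put $F(m,n)=1-G(1-m,1-n)$ and $\lambda=q(q-1)/(q^2+1)$. Then
\begin{equation}\label{eq-F}
\begin{split}
  F(m,n)&=(1+\mu_c-\lambda)m+\lambda n-Q(m,n),\\
  Q(m,n)&=\frac{q-1}{q^2+1}\Bigl(m^2+2mn+(q-2)(m^2+2mn-m^2n)\Bigr).
\end{split}
\end{equation}
On $[0,1]^2$ we have $Q(m,n)+Q(n,m)\asymp(m+n)^2$.
Far from times $0$ and $T$, the probability of a zero message evolves by
$m\mapsto F(m,m)/\nu$. This map has a positive fixed point exactly when
$\mu<\mu_c$, so $\mu_c$ is the critical point of the tree.

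\subsection{Two Boundary Value Problems}

We encode the law of an $\SL_2(\FF_q)$-invariant random subspace $M\subset V$ by
\[
  \bp=\bigl(\PP[M\ne0],\,\PP[M=V]\bigr).
\]
A uniform line has law $\be=(1,0)$.
Laws are ordered coordinatewise,
and $<$ means strict inequality in both coordinates.
Let $\Phi(\bp,\br)$ be the law of $\Gamma_g(A,B,C)$,
for uniform $g$ and independent $A,B,C$ with laws $\bp,\bp,\br$.
Ordered laws have a coupling by nested subspaces, so $\Phi$ is increasing.

Suppose the leaves receive independent subspaces with a common invariant law.
The laws $\bp^k_\pm(t)$ of the messages of $\TT_\pm(t)$ at depth $k$ satisfy
\begin{equation}\label{eq-iteration}
  \bp^{k+1}_+(t)=\int_0^t e^{-\nu(t-s)}
  \bigl[\Phi(\bp^k_+(s),\bp^k_-(s))+\mu\be\bigr]\,ds
\end{equation}
and the time-reversed equation for $\bp_-^{k+1}$.
For open messages, the latter has the extra term $e^{-\nu(T-t)}(1,1)$.
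The fixed points of this iteration are the law-valued solutions of
\begin{equation}\label{eq-ode}
\begin{split}
  \dot\bp_+&=\Phi(\bp_+,\bp_-)+\mu\be-\nu\bp_+,\\
  -\dot\bp_-&=\Phi(\bp_-,\bp_+)+\mu\be-\nu\bp_-,
\end{split}
\end{equation}
with the appropriate boundary values.
The \emph{open problem} is \eqref{eq-ode} with
$\bp_+(0)=(0,0)$ and $\bp_-(T)=(1,1)$.
If all leaves receive $0$, or all receive $V$,
the iterates are monotone and converge to a solution.

\begin{lem}\label{lem-sliding}
  For $\mu>0$, the open problem has exactly one solution.
\end{lem}
\begin{proof}
  Every solution satisfies
  \begin{equation}\label{eq-strict}
    \bp_+(t)>(0,0)\ \text{ for }t>0,\qquad \bp_-(t)<(1,1)\ \text{ for }t<T.
  \end{equation}
  Indeed, $\bp_+(s)$ gives positive mass to lines for $s>0$, because $\mu>0$,
  and $\bp_-(s)$ gives mass at least $e^{-\nu T}$ to $V$.
  If $A,B$ are lines and $C=V$, the output is $V$ with probability
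  $\lambda>0$, by Lemma~\ref{lem-gate} and \eqref{eq-duality}.
  This proves the first inequality, and the second is dual to it.

  Let $\bp$ and $\br$ be solutions. Call $s\in(0,T]$ \emph{good} if
  \[
    D_\pm(t):=\br_\pm(t+s)-\bp_\pm(t)>(0,0)\qquad\text{for all }t\in[0,T-s].
  \]
  By \eqref{eq-strict}, $s=T$ is good.
  By continuity, the good set is open in $(0,T]$.
  Suppose $s>0$ is a limit of good values. Then $D_\pm\ge(0,0)$.
  As $\Phi$ is increasing and \eqref{eq-ode} is autonomous,
  \[
    \dot D_+\ge-\nu D_+,\qquad -\dot D_-\ge-\nu D_- .
  \]
  Both $D_+(0)$ and $D_-(T-s)$ are strictly positive by \eqref{eq-strict},
  so $s$ is good. Hence every $s\in(0,T]$ is good.
  Letting $s\to0$ gives $\br\ge\bp$, and by symmetry $\br=\bp$.
\end{proof}

Closed messages with isotropic leaves are isotropic.
Their laws have the form $(1-m_\pm,0)$,
and \eqref{eq-ode} becomes the \emph{closed problem}
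\begin{equation}\label{eq-closed}
\begin{aligned}
  \dot m_+&=F(m_+,m_-)-\nu m_+, & m_+(0)&=1,\\
  -\dot m_-&=F(m_-,m_+)-\nu m_-, & m_-(T)&=1,
\end{aligned}
\end{equation}
for functions with values in $[0,1]$.
If all leaves receive $0$, or all receive uniform lines,
the iterates are again monotone and converge to a solution.

\begin{lem}\label{lem-concave}
  The closed problem has exactly one solution.
\end{lem}
\begin{proof}
  The coefficients of $G$ are nonnegative,
  so $\theta\mapsto F(\theta m,\theta n)$ is concave on $[0,1]$.
  Hence $F(\theta m,\theta n)\ge\theta F(m,n)$.
  Given two solutions $m,n$, take the largest $\theta\in[0,1]$
  with $m_\pm\ge\theta n_\pm$ everywhere.
  The integral form of \eqref{eq-closed} gives
  $m_\pm\ge\theta n_\pm+(1-\theta)e^{-\nu T}$. This forces $\theta=1$.
  Exchanging $m$ and $n$ finishes the proof.
\end{proof}

From now on, $m_\pm$ is the solution of the closed problem,
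and $(1-y_\pm,x_\pm)$ is the solution of the open problem.
Thus $x_\pm$ and $y_\pm$ are the probabilities that an open message is $V$
and $0$. We put $h_\pm=x_\pm-y_\pm$.
Uniqueness, time reversal, and \eqref{eq-duality} give
\begin{equation}\label{eq-symmetry}
  m_-(t)=m_+(T-t),\qquad h_-(t)=-h_+(T-t).
\end{equation}
Assign $0$ to all leaves, and suppose the closed message is a line.
The open message contains this line,
and is orthogonal to it by Lemma~\ref{lem-conservation},
whose proof applies to truncated trees.
So the two messages are equal, and
\begin{equation}\label{eq-domination}
  |h_\pm|\le x_\pm+y_\pm\le m_\pm .
\end{equation}

\subsection{Interpolation in the Measurement Rate}

We perturb the closed webs slightly.
Let $n=\lfloor N^{1/4}\rfloor$, choose $j$ uniformly in $\{0,\dots,n-1\}$,
and mark $j$ independent uniform points of $\{1,\dots,N\}\times[0,T]$
as \emph{pins}.
A \emph{pinned} web is a closed web that vanishes at every pin.
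The pinned webs have codimension at most $2n$ in $K^\cl$.

The next proposition says that the two boundary value problems
describe the actual circuit.

\begin{prop}\label{prop-local}
  Fix $\mu>0$ and $t\in(0,T)$, and cut the first worldline at time $t$.
  Let $W\subset V^2$ be the space of values at the two loose ends,
  either of the open webs or of the pinned webs.
  As $N\to\infty$, $W$ converges in law to $M_+\times M_-$,
  where $M_+$ and $M_-$ are independent invariant subspaces.
  Their laws are $(1-y_\pm(t),x_\pm(t))$ for open webs,
  and $(1-m_\pm(t),0)$ for pinned webs.
\end{prop}

Define
\begin{equation}
  J_{T,\mu}(t)=\frac{m_+m_--(x_++y_+)(x_-+y_-)}{q+1}+x_+y_-+y_+x_- .
\end{equation}
Since $(x_++y_+)(x_-+y_-)=h_+h_-+2(x_+y_-+y_+x_-)$,
the bound \eqref{eq-domination} gives
\begin{equation}\label{eq-J}
  J_{T,\mu}\ge\frac{m_+m_--h_+h_-}{q+1}\ge0 .
\end{equation}

\begin{cor}\label{cor-formula}
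  As $N\to\infty$, $\EE S_N/N$ converges to
  \begin{equation}\label{eq-formula}
    s_T(\mu)=1-\int_0^\mu\!\int_0^T J_{T,\mu'}(t)\,dt\,d\mu' .
  \end{equation}
\end{cor}
\begin{proof}
  Insert a measurement with uniform lines $\ell,\ell'$
  on the first worldline at time $t$.
  The dimension of the space of open, or pinned, webs increases by
  \begin{equation}\label{eq-increment}
    \dim\bigl(W\cap(\ell\times\ell')\bigr)-\dim\bigl(W\cap\{(v,v):v\in V\}\bigr).
  \end{equation}
  Let $W=M_+\times M_-$, and condition on the two dimensions.
  The mean of \eqref{eq-increment} is $1/(q+1)$ if at least one factor is a
  line, $1$ if one factor is $0$ and the other is $V$, and $0$ otherwise.
  By Proposition~\ref{prop-local}, the mean for open webs minus the mean
  for pinned webs tends to $J_{T,\mu}(t)$.

  The derivative of a Poisson expectation with respect to the rate is the
  expected effect of one more point, integrated over its position.
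  So the $\mu$-derivative of each expected dimension is $N$ times the integral
  over $t$ of the mean of \eqref{eq-increment}.
  Now use \eqref{eq-ranks}, $S_N(T,0)=N$, $n=o(N)$, and bounded convergence.
\end{proof}

\section{Proof of Proposition~\ref{prop-local}}

We first show that pinned webs do not correlate different loose ends.
The first step below is a version of the pinning lemma of \cite{Mon,CEGHR}.
The second uses the symmetry of the circuit to separate the two sides of a cut.

\begin{lem}\label{lem-pinning}
  Fix $\mu>0$ and $t_1,\dots,t_k\in(0,T)$.
  For $i\le k$, cut worldline $i$ at time $t_i$,
  and let $X\subset V^{2k}$ be the space of values of pinned webs
  at the loose ends.
  With probability tending to $1$, $X$ is a product of $2k$ subspaces of $V$,
  each of which is $0$ or a line.
\end{lem}
\begin{proof}
  Say that $X$ \emph{splits} if it is a product of $k$ subspaces of $V^2$,
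  one for each cut. We begin by proving that $X$ splits with high probability.

  Add $n+k$ independent measurements at uniform points of an uncut circuit
  without pins.
  Let $r_j$ be the expected dimension of the projection of $K^\cl$
  to the sides of the first $j$ of them,
  and let $\rho_j=r_{j+1}-r_j\in[0,2]$.
  Restrict to closed webs that vanish at these $j$ measurements,
  and consider the projections to the next $k$.
  By exchangeability, the sum of their dimensions minus the dimension of the
  joint projection has mean $\sum_{i=0}^{k-1}(\rho_j-\rho_{j+i})$.
  This difference is a nonnegative integer,
  and it vanishes exactly when the joint projection splits.
  Its means sum to at most $k^2$ over $0\le j<n$.
  So for uniform $j$, the joint projection splits with probability
  at least $1-k^2/n$.

  Here the first $j$ added measurements act as pins.
  Deleting the last $n-j$ changes the law of the circuit by $o(1)$ in total
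  variation, because the number of original measurements is Poisson
  with mean $\mu TN\gg n^2$.
  The joint projection is then $X\cap\prod_e\ell_e$,
  where $X$ comes from $k$ cuts at uniform points
  and the $2k$ lines $\ell_e$ are uniform and independent of $X$.
  If $X$ does not split, it contains a vector whose restriction to some cut,
  extended by zero, is not in $X$.
  That vector lies in $\prod_e\ell_e$ with probability at least $(q+1)^{-2k}$,
  and then the intersection does not split either.
  Hence $X$ splits with probability $1-o(1)$ when the cuts are uniform.

  This remains true given that the $i$th cut is within time $\delta$ of $t_i$
  for every $i$, where $\delta>0$ is fixed.
  Moving the cuts to the times $t_i$ changes $X$ only if they pass an event
  or a pin, which has probability $O(k\nu\delta)+o(1)$.
  Let $\delta\to0$ and use the symmetry of the labels.
  We conclude that $X$ splits with probability $1-o(1)$
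  for any fixed times, distinct or not.

  Apply this conclusion to $2k$ cuts,
  with both worldlines $i$ and $k+i$ cut at time $t_i$.
  Exchanging the labels $i$ and $k+i$ at all times after $t_i$, for each $i$,
  preserves the law of the circuit and the pins.
  So the space of values at the $4k$ ends is, with high probability,
  a product in two ways.
  In the first, each past end is paired with the future end of the same
  worldline. In the second, it is paired with the future end of the partner
  worldline.
  The space is invariant under coordinate projection to any pair of either
  kind, and therefore under projection to any single end.
  So it is a product over all $4k$ ends.
  Rejoining the last $k$ cuts leaves $X$ equal to the product of the other
  $2k$ factors. Each factor is isotropic by Lemma~\ref{lem-conservation}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-local}]
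  Fix $k\ge1$ and explore to depth $k$ from the cut.
  We may assume that every gate found leads to a new worldline
  and that there is no pin on the explored worldlines.
  A web of the two truncated trees that vanishes on the leaves
  extends by zero to the circuit. Hence
  \begin{equation}\label{eq-lower}
    W\supset M_+^{k}\times M_-^{k},
  \end{equation}
  where $M_\pm^k$ are the open, or closed, messages with all leaves $0$.
  As $k\to\infty$, their laws converge to the ones in the statement.
  It suffices to show that \eqref{eq-lower} is an equality with probability
  tending to $1$ as $N\to\infty$ and then $k\to\infty$.

  For open webs, $W$ is contained in the product of the messages with all
  leaves $V$. By Lemma~\ref{lem-sliding}, the expected dimensions of the two
  products have the same limit. This proves the open case.

  For pinned webs, condition on the explored region.
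  It meets boundedly many worldlines,
  each in a single interval, which may be a point.
  The rest of the circuit is distributed as a circuit conditioned to have no
  events in these intervals, with one cut made in each interval.
  The conditioning has probability bounded below uniformly in $N$.
  So Lemma~\ref{lem-pinning} applies, and with high probability the exterior
  imposes a separate constraint at each leaf, given by $0$ or a line.
  Enlarge each constraint to a line, by a rule that depends only on the
  exterior. Then $W$ is contained in the product of the closed messages with
  these lines at the leaves.

  Given the shape of the explored region, its gates are uniform and
  independent of the exterior. Every leaf is attached to one of these gates.
  So the messages have the same law as if the leaves received independent
  uniform lines. By Lemma~\ref{lem-concave}, their expected dimensions have
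  the same limit as those of $M_\pm^k$. This proves the pinned case.
\end{proof}

\section{Proofs of Theorems~\ref{thm-limit} and~\ref{thm-main}}

\begin{proof}[Proof of Theorem~\ref{thm-limit}]
  Adding or deleting one event changes each dimension in \eqref{eq-ranks}
  by at most $4$. Given their number, the events are independent.
  The bounded differences inequality and the Poisson tail bound therefore show
  that $\PP[|S_N-\EE S_N|>\delta N]$ is exponentially small in $N$
  for each $\delta>0$.
  Convergence follows from Corollary~\ref{cor-formula}
  and the Borel--Cantelli lemma.
  Monotonicity in $T$ is inherited from $S_N$,
  and monotonicity in $\mu$ follows from \eqref{eq-J} and \eqref{eq-formula}.
\end{proof}

For the rest of the paper, put
\[
  \eps=\mu_c-\mu,\qquad a=m_+(T/2)=m_-(T/2).
\]
We will bound the entropy in terms of $a$, and then estimate $a$.

The upper bound uses a second interpolation,
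which separates the circuit into its two halves.
For $\theta\in[0,1]$, add a measurement at time $T/2$ to each worldline
independently with probability $\theta$.
In the corresponding trees, an edge that crosses time $T/2$
ends there at a measurement with probability $\theta$.
Let $m^\theta_\pm$ be the limiting probabilities that the closed messages
are $0$, when all leaves receive $0$.
The iteration for these probabilities differs from the original one only by a
factor $1-\theta$ at each crossing.
So $m_\pm^\theta\le m_\pm$, and $m^\theta_\pm$ satisfy the differential
equations in \eqref{eq-closed} away from $T/2$.
By time reversal, their one-sided limits at $T/2$ satisfy
\begin{equation}\label{eq-jump}
  m^\theta_+\bigl(\tfrac T2-\bigr)=m^\theta_-\bigl(\tfrac T2+\bigr)=:a_\theta\le a,
  \qquad
  m^\theta_+\bigl(\tfrac T2+\bigr)=(1-\theta)a_\theta .
\end{equation}

\begin{lem}\label{lem-layer}
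  We have $s_T(\mu)\le4\int_0^1a_\theta^2\,d\theta\le4a^2$.
\end{lem}
\begin{proof}
  At $\theta=1$ every qudit is measured at time $T/2$, and the entropy is $0$.
  Hence $\EE S_N/N=\int_0^1\Delta_\theta\,d\theta$, where $\Delta_\theta$ is the
  expected loss of entropy when the measurement at time $T/2$
  on the first worldline is switched on.

  Cut the first worldline there, and let $W^\cl\subset W^\op$ be the spaces of
  loose-end values of closed and open webs. No pins are used.
  Suppose that $(v,0)\in W^\cl$ for some $v\ne0$, and let $L$ be its line.
  By Lemma~\ref{lem-conservation}, the first coordinate of every vector in
  $W^\op$ lies in $L$. So $W^\op=L\times M^\op$ and $W^\cl=L\times M^\cl$
  for some subspaces $M^\op,M^\cl$.

  We may rejoin the cut through an independent uniform
  $\gamma\in\SL_2(\FF_q)$, since $\gamma$ can be absorbed into the preceding
  event or the initial condition without changing the law of the circuit.
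  In place of \eqref{eq-increment} we then have
  \[
    \dim(L\cap\ell)+\dim(M\cap\ell')-\dim(M\cap\gamma L),
  \]
  with $M=M^\op$ or $M=M^\cl$. Its conditional mean is $1/(q+1)$ in both
  cases, so the conditional mean loss of entropy is zero.
  The same holds if $W^\cl$ contains a nonzero vector $(0,v)$.

  In the remaining case the loss is at most $4$.
  The inclusion \eqref{eq-lower} holds for the modified circuit too,
  so this case has probability at most $a_\theta^2+o(1)$.
  The lemma follows from Fatou's lemma.
\end{proof}

\begin{lem}\label{lem-scale}
  For each $R>0$ there are $a_0,c,C>0$, depending only on $R$ and $q$,
  with the following property. If $a\le a_0$ and $|\eps|\le Ra$, then
  \[
    \int_0^TJ_{T,\mu}(t)\,dt\ge c\,a^{3/2}
    \qquad\text{and}\qquad
    s_T(\mu)\le C\,a^{5/2}.
  \]
\end{lem}
\begin{proof}
  Constants in this proof depend only on $R$ and $q$.
  Wherever $m_\pm\le2a$, each of the pairs $f=m$, $f=m^\theta$, and $f=h$
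  satisfies
  \begin{equation}\label{eq-linear}
    |f_\pm|\le2a,\qquad \dot f_\pm=\lambda(f_--f_+)+O(a^2),
  \end{equation}
  except that $m^\theta$ jumps at $T/2$.
  For $m$ and $m^\theta$ this follows from \eqref{eq-F} and \eqref{eq-closed}.
  For $h$, note that $1+h_\pm$ is the mean dimension of an open message.
  By \eqref{eq-domination}, two or more inputs of a gate fail to be lines with
  probability $O(a^2)$. Three lines produce a line.
  Two lines and a zero produce a line or zero,
  with the probabilities recorded in the linear part of $F$.
  By \eqref{eq-duality}, two lines and $V$ produce a line or $V$
  with the same probabilities. So \eqref{eq-ode} gives
  \[
    \dot h_+=(1+\mu_c-\lambda)h_++\lambda h_--\nu h_++O(a^2),
  \]
  and the time-reversed equation for $h_-$. This is \eqref{eq-linear}.

  Subtracting the two equations in \eqref{eq-linear} shows that
  $f_--f_+$ has derivative $O(a^2)$.
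  For $f=m$ this difference vanishes at $T/2$. Integrating twice gives
  \[
    m_\pm(T/2+\tau)=a+O\bigl(a^2(\tau+\tau^2)\bigr)
  \]
  for as long as $m_\pm\le2a$.
  Hence, for small enough constants $c_1$ and $a_0$, we have
  $a/2\le m_\pm\le3a/2$ on the interval $I=(T/2,\,T/2+c_1a^{-1/2})$.
  This interval lies inside $[0,T]$, because $m_-(T)=1$.

  For each of the three pairs, $f_--f_+$ varies by $O(a^{3/2})$ on $I$.
  Its average over $I$ is also $O(a^{3/2})$,
  as we see by integrating \eqref{eq-linear}. Therefore
  \begin{equation}\label{eq-gradient}
    f_--f_+=O(a^{3/2}),\qquad \dot f_\pm=O(a^{3/2})\qquad\text{on }I.
  \end{equation}

  Take $f=h$. By \eqref{eq-symmetry}, $h_-(T/2)=-h_+(T/2)$,
  so both are $O(a^{3/2})$.
  Thus $|h_\pm|\le a/4$ on an initial part of $I$
  of length at least $c_2a^{-1/2}$.
  There \eqref{eq-J} gives $J_{T,\mu}\ge3a^2/(16(q+1))$,
  which proves the first bound.

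  Take $f=m^\theta$. By \eqref{eq-jump} and \eqref{eq-gradient},
  $\theta a_\theta=O(a^{3/2})$. Lemma~\ref{lem-layer} now gives
  \[
    s_T(\mu)=O\left(\int_0^1\min\{a^2,a^3\theta^{-2}\}\,d\theta\right)
    =O(a^{5/2}). \qedhere
  \]
\end{proof}

\begin{lem}\label{lem-a}
  If $0<\mu<\mu_c$, then $a$ converges as $T\to\infty$
  to a limit $m_*\asymp\eps$.
  If $\mu_c\le\mu\le\mu_c+1$ and $T\ge C$, then
  \[
    a\le CT^{-2},\qquad a+|\eps|\ge cT^{-2},\qquad a\le Ce^{-c\sqrt{|\eps|}\,T},
  \]
  where $c,C>0$ depend only on $q$.
\end{lem}
\begin{proof}
  Let $\mu<\mu_c$, and let $m_*$ be the largest fixed point in $[0,1]$
  of the increasing map $\phi(m)=F(m,m)/\nu$.
  It is positive, since $\phi'(0)>1$ and $\phi(1)<1$.
  By \eqref{eq-F}, $\eps m_*=Q(m_*,m_*)\asymp m_*^2$, so $m_*\asymp\eps$.
  The iterates for the closed problem with all leaves $0$ decrease from $1$
  to $m_\pm$, and by induction they are at least $m_*$.
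  As $T\to\infty$, a tree of depth $k$ rooted at $T/2$ is unlikely to reach
  time $0$ or $T$, so the $k$th iterate at $T/2$ tends to $\phi^k(1)$.
  Since $\phi^k(1)$ decreases to $m_*$, we get $a\to m_*$.

  Now let $-1\le\eps\le0$. Put $\sigma=m_++m_-$ and $d=m_--m_+$.
  By \eqref{eq-G}, the ratio $(G(u,v)-G(v,u))/(u-v)$ lies in $[0,1]$.
  So \eqref{eq-F} and \eqref{eq-closed} give
  \[
    \dot\sigma=\kappa d\quad\text{with }\mu\le\kappa(t)\le\nu,
    \qquad
    \dot d\asymp|\eps|\sigma+\sigma^2 .
  \]
  At $T/2$ we have $d=0$ and $\sigma=\sigma_0:=2a>0$.
  After that time $d$ is positive and $\sigma$ increases, ending at
  $\sigma(T)\in[1,2]$.
  Integrating $d\,\dot d\asymp(|\eps|\sigma+\sigma^2)\dot\sigma$
  and separating variables yields
  \[
    T\asymp\int_{\sigma_0}^{\sigma(T)}
    \frac{dz}{\sqrt{|\eps|(z^2-\sigma_0^2)+z^3-\sigma_0^3}} .
  \]
  Dropping either term under the square root bounds the integral
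  by $C\sigma_0^{-1/2}$ and by $|\eps|^{-1/2}\log(4/\sigma_0)$.
  These bounds give the first and third inequalities.
  By the first, $2\sigma_0\le1$ for large $T$.
  The range $[\sigma_0,2\sigma_0]$ then contributes at least
  $c(|\eps|+\sigma_0)^{-1/2}$ to the integral, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
  Since $s_T\ge0$, formula \eqref{eq-formula} gives, for $\mu_1>\mu$,
  \begin{equation}\label{eq-lower-entropy}
    s_T(\mu)\ge\int_\mu^{\mu_1}\!\int_0^TJ_{T,\mu'}(t)\,dt\,d\mu' .
  \end{equation}

  Let $\eps>0$ be small. By Lemmas~\ref{lem-scale} and~\ref{lem-a},
  for all large $T$ we have $s_T(\mu)\le C\eps^{5/2}$
  and $\int_0^TJ_{T,\mu}\,dt\ge c\,\eps^{3/2}$.
  Take $\mu_1=\mu_c$ in \eqref{eq-lower-entropy}
  and apply Fatou's lemma as $T\to\infty$.
  This gives $s(\mu)\asymp\eps^{5/2}$ for small $\eps$.
  As $s$ is nonincreasing and at most $1$,
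  the same holds for all $0<\mu<\mu_c$. This proves (1).

  By Lemma~\ref{lem-a}, there is $c'>0$ such that $a\asymp T^{-2}$
  uniformly for $\mu_c\le\mu\le\mu_c+c'T^{-2}$, once $T$ is large.
  Lemma~\ref{lem-scale} gives $s_T(\mu_c)\le CT^{-5}$,
  and $\int_0^TJ_{T,\mu}\,dt\ge cT^{-3}$ throughout this range.
  Then \eqref{eq-lower-entropy} gives $s_T(\mu_c)\ge cc'T^{-5}$.
  Monotonicity in $T$ extends both bounds to all $T\ge1$,
  with different constants. This proves (2).

  Finally, Lemmas~\ref{lem-layer} and~\ref{lem-a} show that
  $s_T(\mu)\le4a^2$ decays exponentially when $\mu_c<\mu\le\mu_c+1$.
  Monotonicity in $\mu$ covers larger rates. This proves (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG}
S.~Aaronson and D.~Gottesman.
\newblock Improved simulation of stabilizer circuits.
\newblock {\em Physical Review A}, 70:052328, 2004.

\bibitem{BGT}
M.~Bayati, D.~Gamarnik, and P.~Tetali.
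\newblock Combinatorial approach to the interpolation method and scaling limits
  in sparse random graphs.
\newblock {\em The Annals of Probability}, 41(6):4080--4115, 2013.

\bibitem{BN}
H.~Berestycki and L.~Nirenberg.
\newblock On the method of moving planes and the sliding method.
\newblock {\em Boletim da Sociedade Brasileira de Matem\'atica}, 22:1--37, 1991.

\bibitem{BLNPR}
H.~Bombin, D.~Litinski, N.~Nickerson, F.~Pastawski, and S.~Roberts.
\newblock Unifying flavors of fault tolerance with the ZX calculus.
\newblock {\em Quantum}, 8:1379, 2024.

\bibitem{CEGHR}
A.~Coja-Oghlan, A.~Erg\"ur, P.~Gao, S.~Hetterich, and M.~Rolvien.
\newblock The rank of sparse random matrices.
\newblock {\em Random Structures \& Algorithms}, 62:68--130, 2023.

\bibitem{FNS}
X.~Feng, A.~Nahum, and B.~Skinner.
\newblock Measurement-induced phase transitions on dynamical quantum trees.
\newblock {\em PRX Quantum}, 4:030333, 2023.

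\bibitem{FC}
B.~Fert\'e and X.~Cao.
\newblock Solvable model of quantum-Darwinism-encoding transitions.
\newblock {\em Physical Review Letters}, 132:110201, 2024.

\bibitem{Got}
D.~Gottesman.
\newblock Fault-tolerant quantum computation with higher-dimensional systems.
\newblock {\em Chaos, Solitons \& Fractals}, 10:1749--1758, 1999.

\bibitem{GH}
M.~Gullans and D.~Huse.
\newblock Dynamical purification phase transition induced by quantum
  measurements.
\newblock {\em Physical Review X}, 10:041020, 2020.

\bibitem{KRU}
S.~Kudekar, T.~Richardson, and R.~Urbanke.
\newblock Threshold saturation via spatial coupling: why convolutional LDPC
  ensembles perform so well over the BEC.
\newblock {\em IEEE Transactions on Information Theory}, 57:803--834, 2011.

\bibitem{LCF}
Y.~Li, X.~Chen, and M.~Fisher.
\newblock Quantum Zeno effect and the many-body entanglement transition.
\newblock {\em Physical Review B}, 98:205136, 2018.

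\bibitem{Mon}
A.~Montanari.
\newblock Estimating random variables from random sparse observations.
\newblock {\em European Transactions on Telecommunications}, 19:385--403, 2008.

\bibitem{NRSR}
A.~Nahum, S.~Roy, B.~Skinner, and J.~Ruhman.
\newblock Measurement and entanglement phase transitions in all-to-all quantum
  circuits, on quantum trees, and in Landau-Ginsburg theory.
\newblock {\em PRX Quantum}, 2:010352, 2021.

\bibitem{RU}
V.~Rathi and R.~Urbanke.
\newblock Density evolution, thresholds and the stability condition for
  non-binary LDPC codes.
\newblock {\em IEE Proceedings -- Communications}, 152:1069--1074, 2005.

\bibitem{SRN}
B.~Skinner, J.~Ruhman, and A.~Nahum.
\newblock Measurement-induced phase transitions in the dynamics of entanglement.
\newblock {\em Physical Review X}, 9:031009, 2019.

\bibitem{SHG}
G.~Sommers, D.~Huse, and S.~Gopalakrishnan.
\newblock Dynamically generated concatenated codes and their phase diagrams.
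\newblock arXiv:2409.13801, 2024.

\bibitem{Vij}
S.~Vijay.
\newblock Measurement-driven phase transition within a volume-law entangled
  phase.
\newblock arXiv:2005.03052, 2020.

\end{thebibliography}
\end{document}
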